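# Eigenvectors in completed cohomology and modularity over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pan proved that an absolutely irreducible, regular de Rham representation occurring in the completed cohomology of modular curves is modular. Jiang extended this to totally real fields. We replace the hypothesis of occurrence by pro-modularity, or, for odd $p$ and adequate residual image, by residual modularity. The resulting modularity lifting theorem holds in all regular weights, for any ramification of $p$, and with no genericity condition. The new step is that every point of the big Hecke algebra has a nonzero eigenspace in a space of $p$-adic quaternionic forms.

## 1. Introduction

Let $F$ be a totally real field of degree $d$, with ring of finite adeles $\mathbb A$. Let $L/\mathbb Q_p$ be finite with ring of integers $\mathcal O$; we enlarge $L$ freely. Throughout,
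$$\rho:G_F\to \mathrm{GL}_2(\mathcal O)$$
is continuous and unramified almost everywhere. It is *regular de Rham* if it is de Rham at every $v\mid p$, with distinct Hodge–Tate weights at every embedding. It is *modular* if it is the representation $\rho_\pi$ attached to a regular algebraic cuspidal automorphic representation $\pi$ of $\mathrm{GL}_2/F$.

### Previous results

For $F=\mathbb Q$, Pan [Pa, Theorem 1.1.2], following Emerton [Em], proved that an absolutely irreducible regular de Rham $\rho$ occurring in completed cohomology is modular. See [Th] for the state of the Fontaine–Mazur conjecture over $\mathbb Q$. Qiu and Su [QS] extended Pan's method to unitary Shimura curves. The strongest generalization I know is the following.

**Theorem J** (Jiang; [J1] in parallel weight, [J2, Theorem 1.1] in general). *Suppose that $\rho$ is absolutely irreducible and regular de Rham. If its Hecke eigenspace in the completed cohomology $\widetilde H^d(U,L)$ of the Hilbert modular variety is nonzero for some neat tame level $U$, then $\rho$ is modular.*

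The eigenspace hypothesis is hard to check. Completed homology is not finitely generated over the big Hecke algebra, so a point of that algebra could a priori have no eigenvector. Jiang checks the hypothesis using the Gelfand–Kirillov dimension results of [BHHMS] and the method of [GN]. His modularity lifting theorem [J2, Theorem 1.2] assumes, besides residual modularity and the Taylor–Wiles condition, that:

- $p$ is inert in $F$;
- $\bar\rho|_{G_{F_p}}$ is semisimple and generic;
- the local lifting rings at the bad places away from $p$ are formally smooth;
- $\det\rho$ is a Teichmüller character times the inverse cyclotomic character.

The other lifting theorems I know also impose conditions at $p$, such as potential diagonalizability [BLGGT], restrictions on the weights, or the complete splitting of $p$ [Ki3].

### New results

Let $S$ be a finite set of finite places containing those above $p$ and those where $\rho$ ramifies. Put $\mathbb H^S=\mathcal O[T_v,S_v:v\notin S]$, and define $x_\rho:\mathbb H^S\to\mathcal O$ by
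$$x_\rho(T_v)=\operatorname{tr}\rho(\mathrm{Frob}_v),\qquad x_\rho(S_v)=q_v^{-1}\det\rho(\mathrm{Frob}_v).$$
"Weight two" always means parallel weight two, with central character of finite order. Consider two hypotheses.

**(P)** $\rho$ is *pro-modular*. That is, there are $S$ and an ideal $\mathfrak n$ supported on $S$ such that, for each $n$, the character $x_\rho\bmod p^n$ factors through the image of $\mathbb H^S$ acting on finitely many weight two cuspidal representations of conductor dividing $\mathfrak np^\infty$.

**(R)** $p$ is odd, $\bar\rho$ is modular, and $\bar\rho(G_{F(\zeta_p)})$ is adequate.

Adequate means absolutely irreducible, with projective image not $\mathrm{PSL}_2(\mathbb F_3)$ if $p=3$, and neither $\mathrm{PSL}_2(\mathbb F_5)$ nor $\mathrm{PGL}_2(\mathbb F_5)$ if $p=5$ [BLGG2, Proposition 2.1.1].

**Theorem 1.** *Let $F$ be any totally real field, and let $\rho$ be absolutely irreducible and regular de Rham. If (P) or (R) holds, then $\rho$ is modular.*

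The representations in Pan's theorem satisfy (P). Case (P) allows $p=2$ and reducible $\bar\rho$. Case (R) has none of the four restrictions listed above.

Let $B_{p,\infty}$ be the quaternion algebra over $\mathbb Q$ ramified at $p$ and $\infty$. Put
$$D=B_{p,\infty}\otimes_{\mathbb Q}F,\qquad X_D=D^\times\backslash(D\otimes_F\mathbb A)^\times .$$
We say that $\rho$ *occurs for $D$* if the $x_\rho$-eigenspace in the space of continuous functions $C(X_D/U,L)$ is nonzero, for some $S$ and some compact open $U\subset\mathrm{GL}_2(\mathbb A^p)$ that is maximal outside $S$. Occurrence in $\widetilde H^d$ is defined in the same way.

**Theorem 2.** *Suppose that $\rho$ satisfies (P) or (R). No $p$-adic Hodge theoretic condition is imposed.*

1. *$\rho$ occurs for $D$.*
2. *If $F$ contains a real quadratic field in which $p$ is inert, then $\rho$ occurs in $\widetilde H^d$.*

**Corollary 3.** *If $p$ is odd, $\rho$ is totally odd and regular de Rham, and $\bar\rho(G_{F(\zeta_p)})$ is adequate, then $\rho$ becomes modular over a finite totally real extension of $F$.*

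Theorem 2 is independent of Theorem J. Theorem 1 and Corollary 3 use Theorem J, which is at present available as a preprint and is not reproved here.

### Method

The duality between Hecke algebras and $q$-expansions gives cusp forms that are eigenforms modulo $p^n$ on the ordinary locus. Some supersingular points lie arbitrarily close to the generic point of that locus. Evaluation on their isogeny classes gives approximate eigenvectors on $X_D$, and admissibility turns these into a true eigenvector.

Evaluation at supersingular points goes back to Serre [Se]. Howe [Ho] developed it $p$-adically to compare completed Hecke algebras over $\mathbb Q$. What we need in addition is the two-sided norm estimate of Proposition 3.4. Combining patching with local density follows an idea of Emerton and Paškūnas [EP]. Jiang [J1] also changes quaternion algebras at an auxiliary prime; we do this with the cycles of Tian and Xiao [TX].

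## 2. Approximate eigenvectors

Fix $\overline{\mathbb Q}_p\cong\mathbb C$. Frobenius elements are geometric and correspond to uniformizers under class field theory. Write $\varepsilon$ for the cyclotomic character and $\mathfrak d$ for the different of $F$. For $\pi$ of weight two, $\rho_\pi$ has Hodge–Tate weights $\{0,1\}$, and $\varepsilon\det\rho_\pi$ has finite order.

Any two splittings of $D\otimes_F\mathbb A^p$ are conjugate, so occurrence for $D$ does not depend on the splitting. Occurrence for $D$ is also invariant under twisting by a continuous character $\chi:G_F\to\mathcal O^\times$: multiply the eigenvector by $\chi\circ\mathrm{Art}\circ\mathrm{Nrd}$. The dual of $\rho$ is a twist of $\rho$. Hence our results do not depend on the normalization of the Eichler–Shimura relation.

Spaces of continuous functions carry the supremum norm.

**Lemma 2.1.** *Let $U$ be maximal outside $S$, and let $x:\mathbb H^S\to\mathcal O$ be a character. Suppose that for every $n$ and every finite set $\Sigma$ of places outside $S$ there are a complete extension $C'/L$ and a function $\varphi\in C(X_D,C')$, fixed by $\prod_{v\in\Sigma}\mathrm{GL}_2(\mathcal O_v)$, such that*
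$$\|\varphi\|=1,\qquad \|u\varphi-\varphi\|\le|p^n|,\qquad \|(t-x(t))\varphi\|\le |p^n|$$
*for all $u\in U$ and $t\in\{T_v,S_v:v\in\Sigma\}$. Then $C(X_D/U,L)[x]\ne0$.*

*Proof.* Let $\Gamma\subset(D\otimes_{\mathbb Q}\mathbb Q_p)^\times$ be compact open, and put
$$M=\varprojlim_{\Gamma'\subset\Gamma}\mathcal O[X_D/U\Gamma'].$$
Since $X_D/U\Gamma$ is finite, $M$ is finitely generated over the noetherian ring $\mathcal O[[\Gamma]]$. The transposed Hecke operators act $\Gamma$-linearly on $M$. We have $C(X_D/U,N)=\operatorname{Hom}^{\rm cont}_{\mathcal O}(M,N)$ when $N=\mathcal O$ or $N$ is a discrete torsion module.

The submodule $\sum_t(t-x(t))M$ is already obtained from the operators $T_v,S_v$ at a finite set of places $\Sigma$. Let $M_x$ be the quotient of $M$ by this submodule.

Apply the hypothesis to this $\Sigma$. The reduction of $\varphi$ modulo $p^n$ is $U$-invariant and defines a homomorphism $M_x\to\mathcal O_{C'}/p^n$ that is not killed by $p^{n-1}$. Thus no power of $p$ kills $M_x$.

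By noetherianity, the $p$-power torsion of $M_x$ is closed and has bounded exponent. The quotient by it is a nonzero compact torsion-free $\mathcal O$-module, hence a product of copies of $\mathcal O$. A nonzero continuous map $M_x\to\mathcal O$ is the required eigenvector. ∎

## 3. Evaluation at supersingular points

### Fourier coefficients

Let $K_1(\mathfrak a)$ denote the integral invertible matrices whose bottom row is $(0,1)$ modulo $\mathfrak a$. For $m\geq1$, let $\mathcal S_m$ be the space of holomorphic weight two adelic cusp forms of level $K_1(p^m)$ at $p$ and arbitrary level away from $p$. It is a smooth $\overline{\mathbb Q}_p$-representation of $\mathrm{GL}_2(\mathbb A^p)$.

For $y\in\mathbb A^\times$, define $a(y,f)$ by the expansion
$$f\begin{pmatrix}yy_\infty&x_\infty\\0&1\end{pmatrix}
=|y|_{\mathbb A}\,\mathrm N(y_\infty)\sum_{\xi\gg0}a(\xi y,f)\,e^{2\pi i\operatorname{Tr}\xi(x_\infty+iy_\infty)}.$$
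Using the $p$-adic absolute value, set
$$\|f\|=\sup_{y\in\mathbb A^\times}|a(y,f)|.$$

### Moduli

An *HBAV* is an abelian scheme $A$ with an $\mathcal O_F$-action whose Lie algebra is locally free of rank one over $\mathcal O_F\otimes\mathcal O_{\rm base}$. Write $\Omega_A$ for its invariant differentials and $\omega_A=(\det\Omega_A)^{\otimes2}$.

In characteristic zero, a form $f\in\mathcal S_m$ is a rule
$$(A,i,\eta)\longmapsto f(A,i,\eta)\in\omega_A.$$
Here $i:\mathcal O_F\otimes\mu_{p^m}\hookrightarrow A$ is $\mathcal O_F$-linear, and $\eta$ is a basis of the rational prime-to-$p$ Tate module. The rule is compatible with base change and with prime-to-$p$ quasi-isogenies. It involves no choice of polarization, because $f$ is a form on $\mathrm{GL}_2$. The action of $g\in\mathrm{GL}_2(\mathbb A^p)$ is its action on $\eta$, multiplied by a fixed integral power of the $p$-adic unit $|\det g|_{\mathbb A}$.

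Fix $N\ge3$ prime to $p$. Let $\mathcal M$ be the disjoint union, over representatives $\mathfrak c$ of the narrow class group, of the moduli schemes of $\mathfrak c$-polarized HBAVs with full level $N$. It is smooth and of finite type over $W(\overline{\mathbb F}_p)$ [Ra]. Let $\mathcal M_m\to\mathcal M$ classify the closed immersions $i$. This map is étale, and it is finite on generic fibres.

Each connected component of $\mathcal M_m$ has geometrically irreducible special fibre. This is Ribet's theorem [DR, §4]; see also [DP] for ramified $p$. The version with full level $N$ follows from the version with $\mu_{N^2p^m}$-level by a prime-to-$p$ isogeny.

Let $\mathcal M^{\rm rig}$ be the Berkovich generic fibre over $\mathbb C_p$ of the $p$-adic completion of $\mathcal M$. Let $Y$ be its preimage in $(\mathcal M_{m,\mathbb C_p})^{\rm an}$. Both spaces are compact. The map $Y\to\mathcal M^{\rm rig}$ is finite étale, hence open. Each component of $\mathcal M$ has a *Gauss point* in $\mathcal M^{\rm rig}$, given by the generic point of its special fibre.

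By a *point* we mean a triple $y=(A,i,\eta)$, where $A$ is an HBAV over $\mathcal O_{C'}$, the field $C'/\mathbb C_p$ is complete and algebraically closed, and $i$ is given on the generic fibre. After a prime-to-$p$ isogeny and a choice of polarization, it gives a point of $Y$. The lattice $\omega_A$ defines $|f(y)|$. If $f$ has level $N$ away from $p$, this is a continuous function on $Y$. Call $y$ *multiplicative* if $i$ extends to a closed immersion over $\mathcal O_{C'}$.

**Lemma 3.1** ($q$-expansion principle). *Let $0\neq f\in\mathcal S_m$ have level $N$ away from $p$. Then $|f(y)|\le\|f\|$ at every multiplicative point. Equality holds at some multiplicative point above a Gauss point. In particular, $\|\cdot\|$ is a $\mathrm{GL}_2(\mathbb A^p)$-invariant norm.*

*Proof.* Every component of $\mathcal M_m$ has a Tate object at a cusp $\operatorname{diag}(b,1)$ with $b\in(\mathbb A^p)^\times$. Its $q$-expansion is $\sum_\xi a(\xi b,f)q^\xi$, up to a $p$-adic unit and one overall constant. We absorb that constant into the identification of forms with sections. Since $a(\cdot,f)$ is invariant under $(\mathcal O_F\otimes\mathbb Z_p)^\times$, these expansions contain every $a(y,f)$.

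Scale $f$ so that the maximum of $|f|$ at the generic points of the special fibre of $\mathcal M_m$ is $1$. By smoothness, $f$ extends to an integral section. Its $q$-expansions and its values at multiplicative points are therefore integral. Its reduction is nonzero on some component, and so has nonzero $q$-expansion there by irreducibility. Thus $\|f\|=1$. The generic point of that component gives the required multiplicative point.

The last assertion holds because changing $\eta$ preserves the set of multiplicative points. ∎

For a point $y$, let $P\subset A$ be the schematic closure of the image of $i$. Put
$$\deg y=v_p\bigl(\det(\Omega_{A/P}\to\Omega_A)\bigr).$$

**Lemma 3.2.** *The function $\deg$ is continuous on $Y$ and depends only on $(A[p^\infty],i)$. We have $\deg y\le md$, with equality exactly at the multiplicative points.*

*Proof.* This is Fargues's degree of $P$, a group scheme of order $p^{md}$. It is at most $md$, with equality if and only if $P$ is of multiplicative type [Fa, §3]. In that case the Cartier dual of $P$ is constant, so $i$ extends.

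Over $Y$, the quotient $A/P$ is a family of polarized abelian varieties with good reduction. The integral metric on $\det\Omega_{A/P}$ is pulled back from the good reduction locus of a Siegel moduli scheme, so it is continuous. Hence $\deg$ is continuous. ∎

### The evaluation map

Let $E/\overline{\mathbb F}_p$ be a supersingular elliptic curve, and put $A_0=E\otimes_{\mathbb Z}\mathcal O_F$. This is an HBAV with $\operatorname{End}^0_{\mathcal O_F}(A_0)\cong D$.

**Lemma 3.3.** *Let $y=(A,i,\eta)$ be a point over $C'$. Suppose that $A$ is prime-to-$p$ isogenous to the base change of $A_0$ modulo some proper principal ideal $\mathfrak a\ni p$ of $\mathcal O_{C'}$. Then there are a $\mathrm{GL}_2(\mathbb A^p)$-equivariant linear map*
$$\mathrm{ev}_y:\mathcal S_m\to C(X_D,C')$$
*and points $(y_z)_{z\in X_D}$, one of which is $y$, such that*
$$\deg y_z=\deg y,\qquad |\mathrm{ev}_y(f)(z)|=|f(y_z)|.$$

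*Proof.* Put $\mathcal G=A[p^\infty]$. It is a deformation of $A_0[p^\infty]$. Choose a generator $e$ of $\omega_A=(\det\Omega_{\mathcal G})^{\otimes 2}$.

Consider triples $(B,\beta,\eta')$ up to prime-to-$p$ quasi-isogeny, where:

- $B/\overline{\mathbb F}_p$ is an HBAV that is $\mathcal O_F$-linearly isogenous to $A_0$;
- $\beta:A_0[p^\infty]\xrightarrow{\sim}B[p^\infty]$ is $\mathcal O_F$-linear;
- $\eta'$ is a basis of the rational prime-to-$p$ Tate module of $B$.

A quasi-isogeny $B\to A_0$ turns $(\beta,\eta')$ into an element of $(D\otimes\mathbb A)^\times$. Every element arises in this way, and the quasi-isogeny is unique up to $D^\times$. So the set of triples is $X_D$, equivariantly for $\mathrm{GL}_2(\mathbb A^p)$.

Let $z=(B,\beta,\eta')$. By the Serre–Tate theorem, $B\otimes\mathcal O_{C'}/\mathfrak a$ has a unique lift $\widetilde B$ whose $p$-divisible group is identified with $\mathcal G$ through $\beta$. The $\mathcal O_F$-compatible alternating pairings on $A_0[p^\infty]$ form a free $\mathcal O_F\otimes\mathbb Z_p$-module of rank one, generated by a prime-to-$p$ polarization of $A$. They all lift to $\mathcal G$. Hence the polarizations of $B$ lift, and $\widetilde B$ is an HBAV.

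Set $y_z=(\widetilde B,i,\eta')$. By Lemma 3.2, $\deg y_z=\deg y$. The reduction of $y$ gives a triple $z$ with $y_z=y$.

We claim that $z\mapsto f(y_z)/e$ is continuous. It is invariant under an open subgroup of $\mathrm{GL}_2(\mathbb A^p)$. So it suffices to check continuity on each orbit of the compact open group $\Gamma=\operatorname{Aut}_{\mathcal O_F}(A_0[p^\infty])$.

Put $R=C(\Gamma,\mathcal O_{C'})$. Over $R/\mathfrak aR$ there is a tautological automorphism $\gamma$ of $A_0[p^\infty]$, because $\Gamma$ acts on each $A_0[p^j]$ through a finite quotient. Apply the Serre–Tate construction to $\beta\gamma$ over each $R/p^j$. The resulting polarized formal family is constant modulo $\mathfrak a$. It therefore maps to an affine open of the moduli scheme, and so is defined over $R$. Evaluating $f/e$ on it gives an element of $R[1/p]=C(\Gamma,C')$. This proves the claim.

Finally, $|\cdot|_{\mathbb A}$ on $(\mathbb A^p)^\times$ extends to the continuous character $b\mapsto|b|_{\mathbb A}\mathrm N(b_p)$ of $\mathbb A^\times/F_+^\times$, with values in $\mathbb Z_p^\times$. Multiply $f(y_z)/e$ by the appropriate power of this character, evaluated at $\mathrm{Nrd}(z)$. This makes the map equivariant and does not change absolute values. ∎

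**Proposition 3.4.** *Let $f_0,\dots,f_s\in\mathcal S_m$ be nonzero. There are a complete field $C'$ and a $\mathrm{GL}_2(\mathbb A^p)$-equivariant linear map $\mathrm{ev}:\mathcal S_m\to C(X_D,C')$ such that*
$$\|\mathrm{ev}(f_0)\|\ge\tfrac12\|f_0\|,\qquad \|\mathrm{ev}(f_j)\|\le2\|f_j\|\quad(0\le j\le s).$$

*Proof.* Choose a common level $N$. The subset of $Y$ on which $|f_j(y)|\ge2\|f_j\|$ for some $j$ is compact. By Lemma 3.1 it contains no multiplicative point. By Lemma 3.2 there is $\delta<md$ such that
$$\deg y>\delta\quad\Longrightarrow\quad |f_j(y)|<2\|f_j\|\ \text{ for all }j.\tag{1}$$

The set
$$W=\{y\in Y:\deg y>\delta,\ |f_0(y)|>\tfrac12\|f_0\|\}$$
is open. By Lemma 3.1, its image in $\mathcal M^{\rm rig}$ is an open neighbourhood of the Gauss point $\zeta$ of some component.

This component contains an $\overline{\mathbb F}_p$-point $b_0$ that is prime-to-$p$ isogenous to $A_0$. Indeed, such isogenies and changes of level structure realize every polarization class and every value of the Weil pairing. The tube of $b_0$ is an open unit polydisc. Let $\zeta_r$ be its Gauss point of radius $r<1$.

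Then $\zeta_r\to\zeta$ as $r\to1$. To see this, let $h$ be a function with nonzero reduction on a connected affine formal neighbourhood of $b_0$. The special fibre of that neighbourhood is integral, so the Taylor expansion of $h$ at $b_0$ has a unit coefficient. Hence $|h(\zeta_r)|\to1=|h(\zeta)|$.

Consequently some $y\in W$ lies above some $\zeta_r$. The deformation parameters of its abelian scheme have absolute value $r<1$, so Lemma 3.3 applies to $y$. Take $\mathrm{ev}=\mathrm{ev}_y$. Every $y_z$ has degree greater than $\delta$, so (1) gives the upper bounds. The point $y_z=y$ gives the lower bound. ∎

## 4. A criterion for occurrence

The criterion below allows auxiliary primes that vary with $n$. This will be needed in case (R). From now on $S$ contains the places dividing $p\mathfrak d$.

**Proposition 4.1.** *Fix $S$ and an integer $c$. Suppose that for every $n\geq1$ and every finite set $\Sigma$ of places outside $S$ we are given:*

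- *a finite set of places $Q$ disjoint from $S\cup\Sigma$;*
- *a reduced finite flat $\mathcal O$-algebra $\mathbf T$, with $\mathcal O$-algebra maps $\mathbb H^{S\cup Q}\to\mathbf T\xrightarrow{\theta}\mathcal O/p^n$ whose composite is $x_\rho\bmod p^n$;*
- *tamely ramified characters $\chi_{v,1},\chi_{v,2}:F_v^\times\to\mathbf T^\times$ for each $v\in Q$.*

*Assume that:*

*(a) Each $\mathcal O$-algebra map $\lambda:\mathbf T\to\overline{\mathbb Q}_p$ gives the eigenvalues of a weight two cuspidal $\pi_\lambda$ unramified outside $S\cup Q$. Its conductor exponent is at most $c$ at each $v\in S$ prime to $p$, and $\rho_{\pi_\lambda}|_{G_{F_v}}\cong\lambda\chi_{v,1}\oplus\lambda\chi_{v,2}$ for $v\in Q$.*

*(b) For $v\in Q$, the characters $\theta\chi_{v,i}$ are unramified, and $\chi_{v,1}(\varpi_v)-\chi_{v,2}(\varpi_v)\in\mathbf T^\times$.*

*Then $\rho$ occurs for $D$.*

*Proof.* We verify Lemma 2.1 for the group
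$$U=\prod_{v\in S,\ v\nmid p}K_1(v^{c+2}\mathfrak d_v)\times\prod_{v\notin S}\mathrm{GL}_2(\mathcal O_v),$$
which does not depend on $n$ or $\Sigma$.

*Step 1: local vectors.* Normalize Kirillov functions as $y\mapsto|y|_v^{-1}W(\operatorname{diag}(y,1))$. Then $a(\cdot,f)$ is the global Kirillov function of $f$. Define $k_v:F_v^\times\to\mathbf T$ as follows.

For $v\notin S\cup Q$, let $k_v(y)$ be the coefficient of $X^{\operatorname{ord}_v y}$ in $(1-T_vX+q_vS_vX^2)^{-1}$. Then $\lambda k_v$ is the spherical vector of $\pi_{\lambda,v}$.

For $v\in S$, let $k_v=\mathbf 1_{\mathcal O_v^\times}$. This is obtained from the newvector by removing its Euler factor and translating by the different. If $\pi_{\lambda,v}$ has conductor exponent $c'$, it is fixed by $K_1(v^{c'+2}\mathfrak d_v)$.

For $v\in Q$, write $\chi_i=\chi_{v,i}$ and $\alpha_i=\chi_i(\varpi_v)$. Put
$$k_v=\frac{\alpha_1\chi_1-\alpha_2\chi_2}{\alpha_1-\alpha_2}\,\mathbf 1_{\mathcal O_v},\qquad
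k'_v=\frac{\alpha_1\chi_1-\alpha_2\chi_2}{\alpha_1-\alpha_2}\,\mathbf 1_{\varpi_v^{-1}\mathcal O_v}.$$
By local-global compatibility, $\pi_{\lambda,v}$ is a tame principal series. Each function $(\lambda\chi_i)\mathbf 1_{\mathcal O_v}$ lies in its Kirillov model and is fixed by the group $I_1$ of integral matrices that are upper unipotent modulo $v$. Indeed, after twisting by $(\lambda\chi_i)^{-1}$, it is either a newvector of conductor $v$ or a $v$-stabilization of a spherical vector.

Hence $\lambda k_v$ is fixed by $\left(\begin{smallmatrix}1&\mathcal O_v\\0&1\end{smallmatrix}\right)$. Also,
$$k'_v(y)=\frac{(\chi_1-\chi_2)(\varpi_vy)}{\alpha_1-\alpha_2}\,\mathbf 1_{\mathcal O_v}(\varpi_vy).$$
So $\lambda k'_v$ is the translate by $\operatorname{diag}(\varpi_v,1)$ of an $I_1$-fixed vector, and is fixed by $\left(\begin{smallmatrix}1&0\\\mathcal O_v&1\end{smallmatrix}\right)$. By (b),
$$\theta k'_v=\theta k_v,\qquad \theta k_v(uy)=\theta k_v(y)\quad(u\in\mathcal O_v^\times).\tag{2}$$

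*Step 2: an approximate eigenform.* Put $k=\prod_vk_v$, so that $k(1)=1$. Let $f_\lambda\in\pi_\lambda$ be the form with $a(\cdot,f_\lambda)=\lambda k$. For large $m$, all the $f_\lambda$ lie in $\mathcal S_m$.

Since $\mathbf T$ is free over $\mathcal O$, we can lift $\theta$ to an $\mathcal O$-linear map $\tilde\theta:\mathbf T\to\mathcal O$. Since $\mathbf T[1/p]$ is étale over $L$, we can write $\tilde\theta=\sum_\lambda c_\lambda\lambda$ with $c_\lambda\in\overline{\mathbb Q}_p$. Set $f=\sum c_\lambda f_\lambda$. Then
$$a(y,f)=\tilde\theta(k(y)),\qquad a(y,tf)=\tilde\theta(t\,k(y))\quad(t\in\mathbb H^{S\cup Q}).$$
It follows that $\|f\|=1$ and $\|(t-x_\rho(t))f\|\le|p^n|$.

*Step 3: approximate invariance.* The norm is invariant and ultrametric, so
$$G_n=\{g\in\mathrm{GL}_2(\mathbb A^p):\|gf-f\|\le|p^n|\}$$
is a group. It contains the part of $U$ away from $Q$.

Let $v\in Q$. The integral upper unipotent matrices at $v$ fix $f$. By (2), $\operatorname{diag}(\mathcal O_v^\times,1)\subset G_n$. Replacing $k_v$ by $k'_v$ gives a form $f'$ fixed by the integral lower unipotent matrices, and (2) gives $\|f-f'\|\le|p^n|$. So these matrices also lie in $G_n$. The three subgroups generate $\mathrm{GL}_2(\mathcal O_v)$. Hence $U\subset G_n$.

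*Step 4: evaluation.* The form $f$ has finitely many $U$-translates. Apply Proposition 3.4 to $f_0=f$ and to the nonzero forms among
$$uf-f\quad(u\in U),\qquad (t-x_\rho(t))f\quad(t\in\{T_v,S_v:v\in\Sigma\}).$$
Rescale $\mathrm{ev}(f)$ to have norm one. It satisfies the conditions of Lemma 2.1 with $4|p^n|$ in place of $|p^n|$. Since $n$ is arbitrary, the lemma applies. ∎

Taking $Q=\varnothing$ proves **Theorem 2(1) in case (P)**. Here $\mathbf T$ is the finite Hecke algebra supplied by (P). Condition (a) holds because Galois conjugates of weight two newforms are weight two newforms of the same conductor.

## 5. The residually modular case

Assume (R). Let $\psi$ be the Teichmüller lift of $\bar\varepsilon\det\bar\rho$, and put $\mu=\psi\varepsilon^{-1}$. Since $p$ is odd, we may twist $\rho$ by a residually trivial character and assume $\det\rho=\mu$.

For $v\in S$, let $R_v$ be the universal lifting ring of $\bar\rho|_{G_{F_v}}$ with determinant $\mu$. By an *allowed component* at $v$ we mean a geometrically irreducible component, over a finite extension of $L$, of:

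- $\operatorname{Spec}R_v[1/p]$, if $v\nmid p$;
- the potentially crystalline locus of Hodge–Tate weights $\{0,1\}$ and some fixed inertial type, if $v\mid p$.

These have dimension $3$ and $3+[F_v:\mathbb Q_p]$ respectively [Ge, §2], [Ki1]. We use three known results.

**(I) Local density.** *The allowed components are Zariski dense in $\operatorname{Spec}R_v[1/p]$.*

Only $v\mid p$ needs comment. Since $p$ is odd, [BIP, Theorem 6.1] says that the potentially crystalline points of any fixed regular weight are dense in the lifting ring without fixed determinant. The map $r\mapsto r\otimes(\mu/\det r)^{1/2}$ is a retraction onto the locus of determinant $\mu$. It preserves the property of being potentially crystalline of weights $\{0,1\}$, because the twisting character is then finitely ramified. This gives (I).

**(II) Taylor–Wiles primes** ([Ki2, Proposition 3.2.5], [KW, §5]). *There is an integer $h$ such that, for each $N\geq1$, there is a set $Q_N$ of $h$ places outside $S$ with the following properties. For $v\in Q_N$, we have $q_v\equiv1\bmod p^N$, and $\bar\rho(\mathrm{Frob}_v)$ has distinct eigenvalues. The ring $\mathcal R_N$ of $S$-framed deformations of determinant $\mu$, unramified outside $S\cup Q_N$, is a quotient of*
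$$R_\infty=\Bigl(\widehat{\bigotimes}_{v\in S}R_v\Bigr)[[X_1,\dots,X_g]],\qquad g=h-d+|S|-1,$$
*as an algebra over the completed tensor product.*

At $v\in Q_N$, the universal deformation is a sum of two tame characters $\chi_{v,1},\chi_{v,2}$ with distinct unramified reductions. Let $\Delta_N$ be the maximal $p$-quotient of $\prod_{v\in Q_N}(\mathcal O_F/v)^\times$. Choose a generator of each factor, giving a surjection $\mathbb Z_p^h\to\Delta_N$. The characters $\chi_{v,1}$ and the framing variables make $\mathcal R_N$ an algebra over
$$\Lambda=\mathcal O[[\mathbb Z_p^h]][[z_1,\dots,z_{4|S|-1}]].$$
Its quotient by the augmentation ideal of $\Lambda$ is the unframed deformation ring unramified outside $S$.

**(III) Weight two lifts.** *Choose an allowed component at each $v\in S$. The unframed deformation ring unramified outside $S$ with these local conditions is finite over $\mathcal O$. For every character $\kappa$ of $\Delta_N$, there is a weight two modular lift of determinant $\mu$, unramified outside $S\cup Q_N$, which lies on these components and on which $\Delta_N$ acts by $\kappa$.*

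This is the finiteness and prescribed-lift theorem for potentially Barsotti–Tate deformations [Ge, §3.1], [BLGG1, Theorem 6.1.5]. The ordinary lifts it requires exist under (R) by [BLGG2, Theorem 2.1.2 and its proof]. Prescribing $\kappa$ amounts to prescribing a component at each $v\in Q_N$.

Call a $\overline{\mathbb Q}_p$-point of $\mathcal R_N$ *modular* if its representation comes from a weight two cusp form. Let $J_N\subset\mathcal R_N$ be the ideal of elements vanishing at all modular points. Let $x_N:\mathcal R_N\to\mathcal O$ be the point given by $\rho$, with any framing.

**Proposition 5.1.** *For each $n$, we have $x_N(J_N)\subset p^n\mathcal O$ for all large $N$.*

*Proof.* Suppose not. For infinitely many $N$, choose $a_N\in R_\infty$ mapping into $J_N$ with $x_N(a_N)\notin p^n\mathcal O$. Lift $\Lambda\to\mathcal R_N$ to a local homomorphism $\iota_N:\Lambda\to R_\infty$. By compactness we may pass to a subsequence on which
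$$a_N\to a,\qquad \iota_N\to\iota,\qquad x_N\to x\in\operatorname{Hom}(R_\infty,\mathcal O).$$
Then $x(a)\ne0$.

Apply (I) to one tensor factor at a time. This gives a point of $R_\infty$ at which $a$ is nonzero and which lies on an allowed component at every $v\in S$. Enlarge $\mathcal O$ so that these components are defined over $L$. Let $A$ be the quotient of $R_\infty$ obtained by replacing each $R_v$ with the ring of the closure of its component. Then $A$ is a domain, $a\ne0$ in $A$, and
$$\dim A=1+3|S|+d+g=h+4|S|=\dim\Lambda.\tag{3}$$

Write $\mathcal R_N\otimes_{R_\infty}A=A/I_N$. By (III), the ring $(A/I_N)/\mathfrak m_\Lambda$ has finite length $s$, independent of $N$. In particular, $A/I_N$ is generated by $s$ elements as a $\Lambda$-module.

Pass to a further subsequence on which $I_N+\mathfrak m_A^j$ is eventually constant for each $j$. Let $I$ be the intersection of these eventual values. Then $I+\mathfrak m_A^j=I_N+\mathfrak m_A^j$ for large $N$. Put $B=A/(I,a)$, and regard it as a $\Lambda$-algebra through $\iota$.

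For each $j$, the ring $B/(\mathfrak m_\Lambda,\mathfrak m_A^j)$ is a quotient of $(A/I_N)/\mathfrak m_\Lambda$ for large $N$. So its length is at most $s$. Hence $B$ is finite over $\Lambda$.

Let $\kappa$ be a point of $\Lambda$ that has finite order on $\mathbb Z_p^h$ and sends each $z_i$ into the maximal ideal of $\mathcal O$. For large $N$, it defines a character of $\Delta_N$. By (III), after choosing the framing, there is a modular point $y_N$ of $A/I_N$ above $\kappa$.

The values of $y_N$ lie in an extension of $L(\kappa)$ of degree at most $s$. There are finitely many such extensions, so a subsequence of the $y_N$ converges to a point $y$ of $A$. It satisfies
$$y(I)=0,\qquad y(a)=\lim y_N(a_N)=0,\qquad y\circ\iota=\kappa.$$
Thus every such $\kappa$ lifts to $B$.

These $\kappa$ are Zariski dense in $\operatorname{Spec}\Lambda$, so the finite map $\Lambda\to B$ is injective. By (3), $\dim B=\dim A$. This is impossible, since $A$ is a domain and $a\ne0$. ∎

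*Proof of Theorem 2(1) in case (R).* Given $n$ and $\Sigma$, choose $N$ so large that Proposition 5.1 holds and $Q_N\cap\Sigma=\varnothing$. The second condition is automatic for large $N$, since $q_v>p^N$ for $v\in Q_N$.

The ideal $\ker(x_N\bmod p^n)$ is open and contains $J_N$. By compactness of $\mathcal R_N$, it contains the intersection of the kernels of finitely many modular points. Let $\mathbf T$ be the quotient of $\mathcal R_N$ by this intersection, and let $\theta$ be induced by $x_N$. Traces and determinants give the map $\mathbb H^{S\cup Q_N}\to\mathbf T$.

We check the conditions of Proposition 4.1. Every point of $\mathbf T$ is conjugate to a chosen point, so it is modular. At $v\nmid p$, every lift of $\bar\rho$ has conductor exponent at most $2+\operatorname{Swan}_v(\bar\rho)$. This gives (a). Condition (b) holds because $\rho$ is unramified at $Q_N$ and the residual Frobenius eigenvalues there are distinct. ∎

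## 6. Transfer to the Hilbert modular variety

The following proposition deduces Theorem 2(2) from Theorem 2(1).

**Proposition 6.1.** *Suppose that $F$ contains a real quadratic field $F_0$ in which $p$ is inert. If $\rho$ occurs for $D$, then it occurs in $\widetilde H^d$.*

*Proof.* Suppose that $\rho$ occurs at level $U$, which we take sufficiently small. Choose a prime $\ell$ that lies below no place of $S$, is unramified in $F$, and is inert in $F_0$. All local degrees of $F$ above $p$ and $\ell$ are even. So $D$ and $B_{\ell,\infty}\otimes F$ are both totally definite and split at all finite places. They are therefore isomorphic.

For $K=UK_p$, let $X_K$ be the fibre over $\overline{\mathbb F}_\ell$ of the smooth integral model of the Hilbert modular variety. By the existence of good toroidal compactifications [Ra], its cohomology with coefficients in $\mathcal O/p^n$ agrees with that of the generic fibre. This identification is compatible with changes of level and with Hecke operators away from $\ell$.

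Restriction to $F_0$ divides the homomorphisms $\tau:\mathcal O_F\to\overline{\mathbb F}_\ell$ into two sets $\Theta^+$ and $\Theta^-$, each of size $d/2$. Frobenius $\sigma$ exchanges them. Let $Z_K\subset X_K$ be the common zero locus of the partial Hasse invariants
$$h_\tau\in H^0(\Omega_{\sigma^{-1}\tau}^{\otimes\ell}\otimes\Omega_\tau^{-1}),\qquad\tau\in\Theta^+.$$
It is smooth and proper of codimension $d/2$, and these equations are transversal [GO]. We need two facts:

(i) $\pi_0(Z_K)=X_D/K$, compatibly with changes of level and Hecke operators away from $\ell$.

(ii) Each component has self-intersection $(-2)^{d/2}$ times an integral power of $\ell$.

Both are special cases of the description in [TX]. We recall the calculation.

Let $M=\bigoplus M_\tau$ be the contravariant Dieudonné module of a point, with Frobenius $\Phi$ and Verschiebung $V$. The point lies in $Z_K$ exactly when
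$$VM_{\sigma\tau}=\Phi M_{\sigma^{-1}\tau}\qquad(\tau\in\Theta^+).$$
Let $M'_\tau$ be this common lattice for $\tau\in\Theta^+$, and put $M'_\tau=M_\tau$ for $\tau\in\Theta^-$. Then $\Phi M'_\tau$ equals $M'_{\sigma\tau}$ for $\tau\in\Theta^-$, and equals $\ell M'_{\sigma\tau}$ for $\tau\in\Theta^+$. In particular, the point is supersingular.

By Lang's theorem, all such modules $M'$ are isomorphic, with automorphism group $\mathrm{GL}_2(\mathcal O_F\otimes\mathbb Z_\ell)$. By the Skolem–Noether theorem, all supersingular HBAVs are $\mathcal O_F$-linearly isogenous. So the abelian variety up to isogeny, together with $M'$ and the level structure, is classified by $X_D/K$.

Conversely, $M$ is recovered from $M'$ by choosing arbitrary lines
$$M_\tau/M'_\tau\subset\ell^{-1}M'_\tau/M'_\tau\qquad(\tau\in\Theta^+).$$
For small $K$, the stabilizers in $D^\times$ are central and fix these lines. Dieudonné theory over perfect rings now gives, for each element of $X_D/K$, a morphism from the perfection of $(\mathbb P^1)^{d/2}$ to $Z_K$ that is injective on points. The images are closed and disjoint, and they cover $Z_K$. This proves (i).

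On the $\tau$-th projective line we have
$$\Omega_\tau=M'_\tau/\ell M_\tau\cong\mathcal O(1),\qquad \Omega_{\sigma^{-1}\tau}^{\otimes\ell}\cong M_\tau/M'_\tau\cong\mathcal O(-1).$$
So the normal bundle of $Z_K$ pulls back to $\bigoplus_{\tau\in\Theta^+}\mathrm{pr}_\tau^*\mathcal O(-2)$. Passing to the perfection changes degrees only by powers of $\ell$. This proves (ii).

Trivialize Tate twists. By (i), the Gysin maps are maps
$$C(X_D/K,\mathcal O/p^n)=H^0(Z_K,\mathcal O/p^n)\longrightarrow H^d(X_K,\mathcal O/p^n).$$
They commute with finite étale pullbacks and traces. Taking the colimit over $K_p$ and then the limit over $n$ gives a map
$$C(X_D/U,\mathcal O)\longrightarrow\widetilde H^d(U,\mathcal O),$$
equivariant for the Hecke operators outside $S$ and $\ell$.

At finite level, the Gysin map followed by restriction to $Z_K$ multiplies each coordinate by the corresponding self-intersection number. By (ii), its kernel is killed by $2^{d/2}$. The same is then true in the limit. Since $C(X_D/U,\mathcal O)$ is torsion-free, the limit map is injective. It remains injective after inverting $p$, so it carries an $x_\rho$-eigenvector to a nonzero $x_\rho$-eigenvector. ∎

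## 7. Modularity

*Proof of Theorem 1.* Choose a real quadratic field $F_0\not\subset F$ in which $p$ is inert, and put $F'=FF_0$. By excluding finitely many $F_0$, we ensure that $\rho|_{G_{F'}}$ is absolutely irreducible and that $\bar\rho(G_{F'(\zeta_p)})=\bar\rho(G_{F(\zeta_p)})$.

Quadratic base change to $F'$ preserves cuspidality of regular weight Hilbert forms, since such forms are not induced from a totally real quadratic extension. Hence (R) passes to $\rho|_{G_{F'}}$.

So does (P). The prime-to-$p$ conductors remain bounded under base change. The Hecke eigenvalues over $F'$ are universal polynomials in those over $F$, so the required congruences are preserved.

By Theorem 2(2), $\rho|_{G_{F'}}$ occurs in the middle degree completed cohomology of the Hilbert modular variety of $F'$. By Theorem J, it is $\rho_{\pi'}$ for some regular algebraic cuspidal $\pi'$. By strong multiplicity one, $\pi'$ is invariant under $\mathrm{Gal}(F'/F)$. It is therefore the base change of some $\pi$ over $F$ [La]. Since $\rho|_{G_{F'}}$ is absolutely irreducible, $\rho$ is a twist of $\rho_\pi$ by a character of $\mathrm{Gal}(F'/F)$. Thus $\rho$ is modular. ∎

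*Proof of Corollary 3.* By Taylor's potential modularity theorem, in the form given in [Sn, §5], $\bar\rho$ becomes modular over a totally real extension linearly disjoint from the field cut out by $\bar\rho$ and $\zeta_p$. Hypothesis (R) holds over that extension, and Theorem 1 applies. ∎

For $p=2$, or for inadequate residual image, Theorem 1 reduces modularity to pro-modularity. We do not prove pro-modularity in those cases.
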